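\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Horn}{Horn}
\title{Positive product formulas for Dunkl--Bessel functions\\ via hyperbolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $J_k$ be the Bessel function of the root system $A_{N-1}$ with
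multiplicity $k=\beta/2$. For $\beta=5,6,8,12$ and every $N$, we prove that
$J_k(a,\cdot)J_k(b,\cdot)$ is the average of the functions $J_k(c,\cdot)$
over a probability measure. This proves R\"osler's product formula conjecture,
equivalently the positivity of $\beta$-addition, in all ranks at these four
values. They include the octonionic value $\beta=8$. The measure comes from a
positive density on hyperbolic plane curves, which replaces Lebesgue measure
on pairs of Hermitian matrices.
\end{abstract}

\medskip
\noindent\textbf{Keywords.} Dunkl operators, product formula,
$\beta$-addition, Horn's problem, hyperbolic polynomials.

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 33C52. Secondary 33C67, 43A62, 60B20, 14P05.

\section{Introduction}\label{sec:intro}

Take two Hermitian $3\times3$ matrices with spectrum $(2,1,0)$, rotate them
independently at random, and add them. The spectrum of the sum is a random
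point of a polygon. Its law depends on whether the entries are real, complex,
quaternionic or octonionic, that is, on their dimension $\beta=1,2,4,8$. For
the spectrum $(3,2,1,0)$ the last choice is no longer available, because
Hermitian octonionic matrices of size four do not form a Jordan algebra.

The equation that characterizes the law of the sum still makes sense. Let
$E_k$ be the Dunkl kernel of the symmetric group $\mathfrak S_N$ with
multiplicity $k=\beta/2$, and let
\[
 J_k(a,\lambda)=\frac1{N!}\sum_{g\in\mathfrak S_N}E_k(ga,\lambda),
 \qquad \mathcal C=\{a\in\R^N:a_1\ge\dots\ge a_N\}.
\]
In the matrix cases, the law $\nu_{a,b}$ on $\mathcal C$ of the sum of two
spectra $a,b$ is determined by
\begin{equation}\label{eq:product}
 J_k(a,\lambda)J_k(b,\lambda)=\int_{\mathcal C}J_k(c,\lambda)\,d\nu_{a,b}(c)
 \qquad(\lambda\in\C^N).
\end{equation}
Does a probability measure solve \eqref{eq:product} for $\beta=8$ and
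$a=b=(3,2,1,0)$? We show that it does, for all spectra of every size, and
that the same holds for $\beta=5,6,12$.

A pair of Hermitian matrices enters \eqref{eq:product} only through the plane
curve $\det(x-sA-tB)=0$. The spectra of $A$, $B$ and $A+B$ are three line
sections of this curve. We construct a positive measure directly on such
curves. The construction uses a normed division algebra of dimension
$\beta-4$, and only through $2\times2$ block matrices. For this reason it
places no restriction on $N$.

\subsection{Background}\label{sec:background}

R\"osler \cite{R99} proved that $E_k(a,\cdot)$ is the Laplace transform of a
probability measure. Jiang, Jing, Liu and Wang \cite{JJLW} obtained this
measure from a reflection chain and determined its null sets. For
$\beta=1,2,4$, its symmetrization is the law of the diagonal of a randomly
rotated matrix. Formula \eqref{eq:product} poses the corresponding question
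for the sum of two matrices, where positivity itself is the problem.

A positive product formula for all root systems and all $k\ge0$ is conjectured
in \cite{R03} and \cite[Section~3]{RV}. It holds in rank one and for the
multiplicities of symmetric spaces. R\"osler proved a radial version
\cite{R03} and treated three continuous families of type $B$ \cite{R07}.
Biane, Bougerol and O'Connell \cite{BBO} proved the case $k=1$ for all finite
reflection groups.

In type $A$ the operation defined by \eqref{eq:product} is called
$\beta$-addition \cite{GM,BCG}. It is a concrete instance of Edelman's
proposal to compute with matrices whose entries have arbitrary dimension
$\beta$ \cite{Ed}. Its positivity is the continuous counterpart of Stanley's
positivity conjecture for products of Jack polynomials
\cite[Conjecture~8.3]{St}. The papers \cite{GM,BCG,KX} record it as open and
study $\nu_{a,b}$ through its moments. The matrix models cover $\beta=1,2,4$
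for all $N$, and $\beta=8$ for $N\le3$; see \cite{Fo} for the octonionic case.

Hyperbolic curves were introduced into Horn's problem by Speyer \cite{Sp},
who used the theorem of Helton and Vinnikov \cite{HV,LPR} to describe the set
of possible spectra. We use the same curves to describe the measure.

\subsection{Main results}\label{sec:main}

Throughout the paper,
\[
 d\in\{1,2,4,8\},\qquad \beta=d+4,\qquad k=\beta/2\in\{\tfrac52,3,4,6\}.
\]
Put $\omega_k(a)=\prod_{i<j}|a_i-a_j|^{2k}$. Let $\Horn(a,b)\subset\mathcal C$
be the set of spectra of $A+B$, where $A$ and $B$ are real symmetric with
spectra $a$ and $b$. It lies in the hyperplane
$\sum c_i=\sum a_i+\sum b_i$.

\begin{theorem}\label{thm:main}
Let $\beta\in\{5,6,8,12\}$ and $N\ge1$. For all $a,b\in\mathcal C$, exactly one
compactly supported probability measure $\nu_{a,b}$ on $\mathcal C$ satisfies
\eqref{eq:product}. It is supported in $\Horn(a,b)$. For almost every $(a,b)$,
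it has the same null sets as the restriction to $\Horn(a,b)$ of Lebesgue
measure on this hyperplane.
\end{theorem}

\begin{corollary}\label{cor:translation}
For these $\beta$, the symmetrized Dunkl translations
$\tau_bf(a)=\int f\,d\nu_{a,b}$ are positive contractions of
$L^r(\mathcal C,\omega_k\,da)$ for $1\le r\le\infty$.
\end{corollary}

Let $\cH_N$ be the set of real forms $p(x,s,t)$ of degree $N$, monic in $x$,
such that $p(\cdot,s,t)$ has $N$ distinct real zeros for every real
$(s,t)\ne(0,0)$. It is open in the affine space of monic forms, which carries
Lebesgue measure $dp$. Write $a(p),b(p),c(p)\in\mathcal C$ for the zeros at
$(s,t)=(1,0),(0,1),(1,1)$.

\begin{theorem}\label{thm:curves}
For these $\beta$ there is a function $F_N$ on $\cH_N$, finite and positive
almost everywhere, with the following properties. The image of $F_N(p)\,dp$
under $p\mapsto(a(p),b(p))$ is a finite positive multiple of
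$\omega_k(a)\omega_k(b)\,da\,db$. For almost every $(a,b)$, the conditional
law of $c(p)$ given $(a(p),b(p))=(a,b)$ is $\nu_{a,b}$.
\end{theorem}

The function $F_N$ is defined by \eqref{eq:G} and \eqref{eq:F}. We do not prove
the conjecture for general $\beta$; Section~\ref{sec:four} identifies the
identity that limits the method. The proof has four steps.
\begin{enumerate}
\item[(a)] \emph{Null vectors.} To two interlacing forms $p,q$ we attach a
measure on null vectors placed at their common zeros. Its fiber integrals are
constant, and this constant defines a density $G(p,q)$.
\item[(b)] \emph{Gamma residues.} For fixed $p$, the residues of $q/p$ on a
line are independent gamma variables under $G$. This comes from exchanging
$q_1$ and $q_2$ in the equation $\psi\cdot\psi=q_1q_2$ on the curve $p=0$.
\item[(c)] \emph{Finite mass.} The symmetry of $G$ in $p$ and $q$ gives an
induction on $N$.
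\item[(d)] \emph{Identification.} The density $G$ is invariant under
$p\mapsto p-usq$. By (b), this map acts on each spectrum as a random rank-one
perturbation, which forces \eqref{eq:product}.
\end{enumerate}
Section~\ref{sec:null} contains step (a), Section~\ref{sec:density} steps (b)
and (c), and Section~\ref{sec:product} step (d). Section~\ref{sec:examples}
works out the case of conics and discusses the four values.

For a complex vector $v$ we write $v^2=v\cdot v=\sum v_i^2$, and $|v|$ for the
Hermitian norm. The notation $\delta(h(x))\,dx$ stands for the Leray measure on
the part of $\{h=0\}$ where $h$ is a submersion. The letter $C$ denotes finite
positive constants. From Section~\ref{sec:density} on, they never depend on
the forms $p,q$.

\section{Null vectors at the zeros of a positive form}\label{sec:null}

\subsection{Positive forms}

Let $\cP=\R[x,s,t]$, graded by degree. A \emph{vertical line} is a set
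$\{(x,s_0,t_0)\}$ with $(s_0,t_0)\in\R^2\setminus\{0\}$ fixed. Take
$p\in\cH_N$ whose complex projective curve is nonsingular, as holds for almost
every $p$, and put $R=\cP/(p)$. Let
\[
 m\in\{1,2\},\qquad \ell=N-3+m,\qquad (N,m)\ne(1,1).
\]
Then $0\le\ell<N$, so $R_\ell=\cP_\ell$. Call $q\in R_{\ell+m}$ \emph{positive}
if $q\,\partial_xp>0$ at all nonzero real zeros of $p$. For $m=1$ this says
that $q(1,0,0)>0$ and that $q$ strictly interlaces $p$ on every vertical line.
Call $q$ \emph{admissible} if, in addition, its zeros on the curve are simple.
Almost every positive $q$ is admissible.

Fix an admissible $q$. The set $Z=\{p=q=0\}\subset\mathbb P^2(\C)$ has
$N(\ell+m)=2n$ points, where $n=\dim\cP_\ell$. None of them is real, so none
lies on a vertical line. We normalize their coordinates by $s(z)=1$. Put
\[
 V=\{v\in\C^Z:v_{\bar z}=\overline{v_z}\}\cong\C^n,\qquad
 \langle v,v'\rangle=\sum_{z\in Z}\kappa_zv_zv'_z,\qquad
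 \kappa_z=\frac1{(\partial_xp\,\partial_tq-\partial_tp\,\partial_xq)(z)} .
\]
The pairing is real and nondegenerate, and $V$ carries the Lebesgue measure of
$\C^n$. Let $V_j\subset V$ be the image of $\cP_j$ under evaluation. The
homogeneous ideal of $Z$ is $(p,q)$, and $\deg p+\deg q-3=2\ell$. The
Euler--Jacobi residue formula and the Cayley--Bacharach theorem \cite{EGH}
therefore give
\begin{equation}\label{eq:CB}
 V_{\ell+i}^\perp=V_{\ell-i}\qquad(i\ge0).
\end{equation}
We identify $L=V_\ell=L^\perp$ with $\cP_\ell$ and give it the monomial basis.

\begin{lemma}\label{lem:squares}
If $\chi_1,\dots,\chi_r\in\cP_\ell$ and $\sum\chi_i^2$ vanishes on $Z$, then
every $\chi_i$ is zero.
\end{lemma}

\begin{proof}
We have $\sum\chi_i^2=qh$ in $R$ with $h\in\cP_{N-3}$. On a vertical line,
$h/\partial_xp$ is nonnegative at the $N$ zeros of $p$. By Lagrange
interpolation these $N$ values have sum zero. Thus each $\chi_i$ has $N$ zeros
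on the line, and its degree is less than $N$.
\end{proof}

\subsection{A determinant}

For $y'\in\R^d$, let $M_{y'}$ be the matrix of left multiplication by $y'$ in
the normed division algebra of dimension $d$. Extend it complex linearly. For
$y=(y_1,y_2,y')\in\C^{d+2}$ define symmetric matrices of size $2d$ by
\[
 \Gamma(y)=\begin{pmatrix}y_1&M_{y'}\\M_{y'}^T&-y_1\end{pmatrix}+iy_2,\qquad
 \Gamma'(y)=\Gamma(y_1,-y_2,y').
\]
The block matrix has trace zero and square $y_1^2+y'^2$. Hence
\begin{equation}\label{eq:clifford}
 \Gamma\Gamma'=\Gamma'\Gamma=y^2,\qquad
 \det\Gamma=\det\Gamma'=(-y^2)^d,\qquad \Gamma(y)^*=\Gamma'(\bar y).
\end{equation}
If $e_1,\dots,e_{d+2}$ is the standard basis and
$\sigma=(\sigma_1,\sigma_2)\in\C^d\oplus\C^d$, then
\begin{equation}\label{eq:fierz}
 \sum_{i}\bigl(\sigma^T\Gamma(e_i)\sigma\bigr)^2
 =(\sigma_1^2-\sigma_2^2)^2-(\sigma_1^2+\sigma_2^2)^2+4\sigma_1^2\sigma_2^2=0 .
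\end{equation}
Indeed, for real $\sigma_2\ne0$, its products with an orthonormal basis of the
algebra form an orthogonal basis of $\R^d$ with lengths $|\sigma_2|$. This is
the classical spinor identity in dimensions $3,4,6,10$; see \cite{BH}.

Write $\psi\in\C^\beta$ as $(\psi_1,\psi_2,y)$ and put
$\psi_\pm=\psi_1\pm i\psi_2$, so that $\psi^2=\psi_+\psi_-+y^2$. Let
\[
 \cN=\{\psi\in\C^\beta\setminus\{0\}:\psi^2=0\},\qquad
 \cN_Z=\{(\psi_z)\in\cN^Z:\psi_{\bar z}=\overline{\psi_z}\}\subset V^\beta .
\]
For $\psi\in\cN^Z$ with all $\psi_{z,-}\ne0$, set
\begin{equation}\label{eq:theta}
 \theta(\psi)=\prod_{z\in Z}\psi_{z,-}^{-d}\cdot
 \det\Bigl[(\sigma,\tau)\mapsto
   \bigl(\Gamma(y_z)\sigma(z)+\psi_{z,-}\tau(z)\bigr)_{z\in Z}\Bigr].
\end{equation}
The map goes from $L_\C^{2d}\oplus L_\C^{2d}$ to $(\C^{2d})^Z$, and both spaces
have dimension $4dn$.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
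\item[(i)] The function $\theta$ extends holomorphically to $\cN^Z$ and is
homogeneous of degree $d$ in each $\psi_z$.
\item[(ii)] On $\cN_Z$ it has no zeros, and its argument is locally constant.
\item[(iii)] With $\eta_z=y_z/\psi_{z,-}$, we have
$\theta=\prod_z\psi_{z,-}^d\cdot g(\eta)$ for a polynomial $g$. Every branch of
$g^{-1/2}$ is annihilated by $\sum_i\partial^2/\partial\eta_{z,i}^2$, for
each $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a single $\psi\in\cN$, let $\Omega(\psi)$ be the exterior product of the
$2d$ rows of the matrix $(\Gamma(y),\psi_-I)$, divided by $\psi_-^d$. By
\eqref{eq:clifford} and its polarization, $H=\Gamma(y)\Gamma(y)^*$ satisfies
$H(2|y|^2-H)=|y^2|^2$. Its trace is $2d|y|^2$, so both roots of this equation
occur $d$ times as eigenvalues. Since $y^2=-\psi_+\psi_-$,
\[
 |\Omega(\psi)|^2=\frac{\det(H+|\psi_-|^2)}{|\psi_-|^{2d}}
 =\bigl(|\psi_-|^2+2|y|^2+|\psi_+|^2\bigr)^d=(2|\psi|^2)^d .
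\]
By Riemann's extension theorem, $\Omega$ extends to a holomorphic family of
nonzero decomposable forms on all of $\cN$. Finally, $\theta$ is the exterior
product of the pullbacks of the $\Omega(\psi_z)$ by evaluation at $z$.

(ii) Let $K(\psi)\subset\C^{4d}$ be the kernel of $\Omega(\psi)$. For
$\psi_-\ne0$ it is the graph of $-\Gamma(y)/\psi_-$. The identity
$1+\Gamma'(y)\Gamma(y)/(\psi_+\psi_-)=0$ shows that $K(\psi)$ and
$K(\bar\psi)$ are orthogonal for the Hermitian product. By continuity this
holds on all of $\cN$.

Suppose that $\theta(\psi)=0$ with $\psi\in\cN_Z$. Then some nonzero
$\Sigma\in L_\C^{4d}$ has $\Sigma(z)\in K(\psi_z)$ for all $z$. The sum of the
squares of the real and imaginary parts of its components is a real form. Its
value at $z$ is $\Sigma(\bar z)^*\Sigma(z)=0$. This contradicts
Lemma~\ref{lem:squares}.

Now conjugate \eqref{eq:theta} and interchange $z$ with $\bar z$. This replaces
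$(\Gamma,\psi_-)$ by $(\Gamma',\psi_+)$. On $\cN$ we have
\[
 \Gamma'\sigma+\psi_+\tau=\frac{\Gamma'}{\psi_-}\,(\psi_-\sigma-\Gamma\tau),
 \qquad \det\frac{\Gamma'}{\psi_-}=\Bigl(\frac{\psi_+}{\psi_-}\Bigr)^d .
\]
Thus $\bar\theta=\pm\theta$ on $\cN_Z$.

(iii) Take the factor $\psi_{z,-}$ out of each row. What remains is, up to a
constant, the determinant of the map
$\sigma\mapsto(\Gamma(\eta_z)\sigma(z))_z$ modulo $L_\C^{2d}$. Since
$L=L^\perp$, this is a constant multiple of the determinant of the quadratic
form
\[
 B_\eta(\sigma)=\sum_z\kappa_z\,\sigma(z)^T\Gamma(\eta_z)\sigma(z)
 \quad\text{on }L_\C^{2d}.
\]
If quadratic forms $A_i$ satisfy $\sum_iA_i(\sigma)^2=0$ identically, then
$\sum_i\partial_{A_i}^2(\det B)^{-1/2}=0$. For $\operatorname{Re}B>0$ this
follows by differentiating the Gaussian integral $\int e^{-B(\sigma)}d\sigma$,
and in general by analytic continuation. By \eqref{eq:fierz}, it applies to
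$A_i=\partial B_\eta/\partial\eta_{z,i}$.
\end{proof}

Let $\delta_V$ be the delta function of $V$, and define a positive measure on
$V^\beta$, carried by $\cN_Z$, by
\begin{equation}\label{eq:U}
 U(\psi)\,d\psi=|\theta(\psi)|^{-1/2}\,\delta_V\bigl((\psi_z^2)_{z\in Z}\bigr)\,d\psi .
\end{equation}
By Lemma~\ref{lem:theta} and compactness, $|\theta|$ is comparable to
$\prod_{z\in Z}|\psi_z|^d$. Dilating one conjugate pair $\psi_z,\psi_{\bar z}$ by
$r>0$ multiplies the measure by $r^{2\beta-4-d}=r^\beta$. So the measure is
locally finite, and on a compact set it gives mass $O(\varepsilon^\beta)$ to
$\{|\psi_z|<\varepsilon\}$. For $f\in V$ without zeros,
\begin{equation}\label{eq:scale}
 U(f\psi)=\prod_{z\in Z}|f_z|^{-k}\cdot U(\psi).
\end{equation}
Let $\Box_z=\sum_i\partial^2/\partial\psi_{z,i}^2$, with Wirtinger derivatives.

\begin{lemma}\label{lem:harmonic}
For each $z\in Z$, we have $\Box_zU=0$ in the sense of distributions on
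$V^\beta$.
\end{lemma}

\begin{proof}
We use Dirac's null cone calculus \cite{Di}. Let $\delta$ be the delta function
of $\C$ and $\delta'$ its holomorphic derivative, so that
$\zeta\delta''(\zeta)=-2\delta'(\zeta)$. If a smooth function $h$ near a point
of $\cN$ satisfies $\sum\psi_i\,\partial h/\partial\psi_i=-\frac d2h$, then
\[
 \Box\bigl(h\,\delta(\psi^2)\bigr)
 =(\Box h)\,\delta(\psi^2)+(2\beta-8-2d)\,h\,\delta'(\psi^2)
 =(\Box h)\,\delta(\psi^2).
\]
By Lemma~\ref{lem:theta}(ii), $|\theta|^{-1/2}$ is locally a constant multiple
of $\theta^{-1/2}$. Extend the latter locally off $\cN^Z$, keeping it
holomorphic and homogeneous. The formula shows that near $\cN_Z$ the
distribution $\Box_zU$ is a continuous function times the Leray measure.

Where all $\psi_{z',-}\ne0$, use the extension in Lemma~\ref{lem:theta}(iii).
It does not depend on $\psi_{z,+}$, and
$\Box=4\partial_+\partial_-+\sum\partial_{y_i}^2$. Hence the continuous function
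vanishes on a dense set, and so everywhere.

It remains to cross the subspaces $\psi_{z'}=0$. Multiply a test function by
cutoffs at scale $\varepsilon$ around these subspaces. The error is
$O(\varepsilon^{\beta-2})$, which tends to zero.
\end{proof}

\subsection{Fiber integrals}

We need the following elementary form of elliptic regularity.

\begin{lemma}\label{lem:elliptic}
Let $E_0$ be a subspace of a real vector space $E$. Let $P$ be a homogeneous
differential operator of order four with constant coefficients, whose symbol
has no zero on $E_0^\perp\setminus\{0\}$. Let $\phi\in C_c^\infty(E)$. For every
positive Radon measure $\mu$ with $P\mu=0$, the image of $\phi\mu$ in $E/E_0$ has
a continuous density bounded by $C\mu(\supp\phi)$, where $C$ does not depend
on $\mu$.
\end{lemma}

\begin{proof}
For $\chi\in E_0^\perp$ with $|\chi|\ge1$, write
$e^{-i\chi}Pe^{i\chi}=P(i\chi)(1-T_\chi)$. The differential operator $T_\chi$ has
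coefficients $O(|\chi|^{-1})$. Testing $P\mu=0$ against $e^{i\chi}\phi$ and
iterating gives
$\int e^{i\chi}\phi\,d\mu=\int e^{i\chi}T_\chi^r\phi\,d\mu$ for every $r$. The
Fourier transform of the image is therefore at most
$C_r(1+|\chi|)^{-r}\mu(\supp\phi)$.
\end{proof}

Let $\pi:V^\beta\to(V/L)^\beta$ be the projection. By Lemma~\ref{lem:squares},
the closed cone $\supp U$ meets $L^\beta$ only at $0$. Thus $\pi$ is proper on
$\supp U$.

The map $\pi$ is also a submersion on $\cN_Z$. Indeed, a covector
$\chi\in(L^\perp)^\beta=L^\beta$ that annihilates the tangent space at $\psi$ has
$\chi_z\in\C\psi_z$ for all $z$, so it vanishes by Lemma~\ref{lem:squares}.
Equivalently,
\begin{equation}\label{eq:onto}
 L^\beta\to V,\quad\chi\mapsto(\psi_z\cdot\chi_z)_{z\in Z},
 \qquad\text{is onto for every }\psi\in\cN_Z .
\end{equation}
Hence, for every $\psi\in V^\beta$, we can define
\[
 I(\psi)=\int_{L^\beta}U(\psi+\chi)\,d\chi\in[0,\infty]
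\]
as a Leray integral over $\cN_Z\cap(\psi+L^\beta)$.

\begin{proposition}\label{prop:constant}
There is a number $\Phi\in(0,\infty)$, depending only on $Z$ and $\ell$, such
that $I=\Phi$ almost everywhere on $V^\beta$. If $i\ge1$ and $f\in\cP_i$ has no
zero on $Z$, then $I=\Phi$ also holds almost everywhere on the subspace
$(f^{-1}V_{\ell+i})^\beta$.
\end{proposition}

\begin{proof}
The symbol of $P=\sum_z\Box_z\Box_{\bar z}$ at $\chi\in V^\beta$ is
$\sum_z|\kappa_z|^4|\chi_z^2|^2$. It has no zero on $L^\beta\setminus\{0\}$. By
Lemmas~\ref{lem:harmonic} and~\ref{lem:elliptic} and properness, $\pi_*U$ has a
continuous density. The measure $U\,d\psi$ is homogeneous of degree
$\beta n=\dim(V/L)^\beta$, so this density has degree zero. Being continuous at
the origin, it is a constant $\Phi$, and $\Phi>0$. Since $I$ is also a density
of $\pi_*U$, the first assertion follows.

For the second assertion we must show that no mass is lost on the sets
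$\psi_z=0$. Let $I_\varepsilon$ be the fiber integral of $U$ times a smooth
cutoff. Choose the cutoff to vanish when some $|\psi_z|\le\varepsilon$, to equal
$1$ when all $|\psi_z|\ge2\varepsilon$, and to increase as
$\varepsilon\downarrow0$. Then $I_\varepsilon$ is continuous,
$I_\varepsilon\le\Phi$, and $I_\varepsilon\uparrow I$ everywhere. Moreover,
\[
 (\Phi-I_\varepsilon)\cdot\text{Lebesgue measure}
 \ \le\ \sum_z\pi_*U_{z,\varepsilon},\qquad
 U_{z,\varepsilon}=\mathbf1_{\{|\psi_z|<2\varepsilon\}}U .
\]

Put $V'=f^{-1}V_{\ell+i}$. It contains $L$, and $V'^\perp=fV_{\ell-i}$ by
\eqref{eq:CB}. The measure $U_{z,\varepsilon}$ is annihilated by
$P_z=\sum_{z'\ne z,\bar z}\Box_{z'}\Box_{\bar z'}$. Suppose that the symbol of
$P_z$ vanishes at $f\chi$, where $\chi\in\cP_{\ell-i}^\beta$. Let $h$ be a
nonzero real linear form vanishing at $z$ and $\bar z$. Then $(h^i\chi)^2$
vanishes on all of $Z$, so $\chi=0$ by Lemma~\ref{lem:squares}.

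Thus Lemma~\ref{lem:elliptic} applies to $U_{z,\varepsilon}$ with
$E_0=V'^\beta$. Take $0\le\phi\in C_c^\infty((V/L)^\beta)$. Multiply the displayed
inequality by $\phi$, project to $(V/V')^\beta$, and compare the continuous
densities at $0$. This gives
\[
 0\le\int_{(V'/L)^\beta}\phi\,(\Phi-I_\varepsilon)\le C\varepsilon^\beta .
\]
Let $\varepsilon\to0$.
\end{proof}

\section{The density on hyperbolic curves}\label{sec:density}

\subsection{Volumes and resultants}

Give $R_j$ the volume element of the monomials of degree less than $N$ in $x$.
For a nonzero homogeneous $g\in R$, possibly complex, give $(R/g)_j$ the quotient
volume element from
\[
 0\longrightarrow R_{j-\deg g}\xrightarrow{\ g\ }R_j
 \longrightarrow(R/g)_j\longrightarrow0 .
\]
This is the volume element defined by the Koszul resolution of $\cP/(p,g)$. Up
to sign, it is symmetric in $p$ and $g$, and it does not change when a multiple
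of one is added to the other. Cayley's formula expresses the resultant of three
ternary forms as the determinant of their Koszul complex
\cite[Chapter~13]{GKZ}. We use it in the form
\begin{equation}\label{eq:cayley}
 \bigl|\det\bigl(h:(R/g)_j\to(R/g)_{j+\deg h}\bigr)\bigr|=|\Res(p,g,h)|
 \qquad(j\ge N+\deg g-2).
\end{equation}

Let $q$ be admissible and put $\varrho=|\Res(p,q,s)|>0$. For $j>2\ell$,
evaluation is an isomorphism $(R/q)_j\to V$. By \eqref{eq:cayley} with $h=s$,
its Jacobian is $v\varrho^{-j}$, where $v>0$ does not depend on $j$. It follows
that
\begin{equation}\label{eq:poisson}
 |\Res(p,q,h)|=\varrho^{\deg h}\prod_{z\in Z}|h(z)| .
\end{equation}
With $\Phi$ from Proposition~\ref{prop:constant}, define
\begin{equation}\label{eq:G}
 G(p,q)=v^{d+1}\varrho^{-\ell(d+k)}\,\Phi\in(0,\infty).
\end{equation}
None of $Z,\ell,\varrho,v$ changes if we interchange the two forms, change the
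sign of one, or add a multiple of one to the other. Hence $G$ is unchanged by
such operations whenever the initial and final pairs are both admissible. For
$r>0$, the ratio $G(p,rq)/G(p,q)$ is a fixed power of $r$.

Put $F_1=1$. For $N\ge2$ put
\begin{equation}\label{eq:F}
 F_N(p)=\int G(p,q)\,e^{-q(1,0,0)}\,dq\in(0,\infty],
\end{equation}
where the integral is over the positive $q\in\cP_{N-1}$. These form an open set
containing $\partial_xp$.

\subsection{Residues on vertical lines}

Let $f=\prod_{i=1}^m(t_is-s_it)$ define $m$ distinct vertical lines. Let $D_f$
be the set of the $mN$ zeros $P=(x,s_i,t_i)$ of $p$ on them. Put
\[
 w^f(q)=\Bigl(\frac{q(P)}{\partial_xp(P)}\Bigr)_{P\in D_f},\qquad
 \gamma(dw)=\frac{w^{k-1}\,dw}{\Gamma(k)}\ \text{ on }(0,\infty).
\]
For $m=1$, the coordinates of $w^f(q)$ add up to $q(1,0,0)$.

\begin{proposition}\label{prop:gamma}
Let $N\ge2$. The image under $w^f$ of the measure $G(p,q)\,dq$ on positive
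$q\in R_{\ell+m}$ is $C\,F_N(p)\,\gamma^{\otimes mN}$. If $m=1$, then $C=1$. The
first assertion also holds for $N=1$ and $f=st$.
\end{proposition}

For $N\ge2$ we compute one measure in two ways. Fix $m_1,m_2\in\{1,2\}$ and put
$\ell_i=N-3+m_i$ and $j=\ell_1+m_2=\ell_2+m_1$. Let $\mathcal Z$ be the set of
triples
\[
 (q_1,q_2,\psi)\in R_{\ell_1+m_1}\times R_{\ell_2+m_2}\times R_j^\beta,
 \qquad \psi^2=q_1q_2\ \text{ in }R_{2j},
\]
such that $q_1,q_2$ are admissible and $\psi$ has no zero on their zero sets
$Z_1,Z_2$.

\begin{lemma}\label{lem:generic}
Let $q_1$ be admissible. The set
$\mathcal M=\{\psi\in R_j^\beta:\psi|_{Z_1}\in\cN_{Z_1}\}$ is a real analytic
manifold, and $(q_1,\psi^2/q_1,\psi)\in\mathcal Z$ for almost every
$\psi\in\mathcal M$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:onto}. It suffices to show that
$q_2=\psi^2/q_1$ has simple zeros for almost every $\psi$. Indeed,
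$q_2\,\partial_xp\ge0$ on the real curve, so $q_2$ then has no real zeros. Also,
a zero of $\psi$ lies outside $Z_1$ and would be a multiple zero of $q_2$.

Suppose that the claim fails. By analyticity, there is an open subset of the
complexification of $\mathcal M$ on which $q_2$ has a multiple zero $\zeta$
depending holomorphically on $\psi$. We may take it so close to $\mathcal M$
that the complexification of \eqref{eq:onto} is onto. The tangent vectors are
the $\dot\psi$ with $\psi\cdot\dot\psi=0$ on $Z_1$. Since $\zeta$ is a multiple
zero, differentiating $q_2(\zeta)=0$ shows that
$\dot q_2=2\psi\cdot\dot\psi/q_1$ vanishes at $\zeta$.

Choose a complex form $h$ of degree $m_2$ with a simple zero on the curve at
$\zeta$ and no zero on $Z_1\setminus\{\zeta\}$. Suppose that $\zeta\in Z_1$.
Choose $\chi\in L_\C^\beta$ such that $\psi\cdot\chi$ is $1$ at $\zeta$ and $0$ on
the rest of $Z_1$. Then $\dot\psi=h\chi$ is tangent and $\dot q_2(\zeta)\ne0$, a
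contradiction.

So $\zeta\notin Z_1$. Any vector of forms of degree $j$ can then be made tangent
by adding some $h\chi$, which does not change its value at $\zeta$. Thus
$\dot\psi(\zeta)$ takes all values in $\C^\beta$, and $\dot q_2(\zeta)=0$ forces
$\psi(\zeta)=0$ throughout the open set. Differentiating this last identity
confines $\dot\psi(\zeta)$ to a line, again a contradiction.
\end{proof}

On $\mathcal Z$, write $\psi=(\psi_1,\psi_2,y)$ as before and consider the
determinants
\[
 \Delta_1=\det\bigl[\Gamma(y)\sigma+\psi_-\tau+q_1\sigma'\bigr],\qquad
 \Delta_2=\det\bigl[\Gamma'(y)\sigma'+\psi_-\tau'+q_2\sigma\bigr].
\]
Here $\sigma,\tau\in R_{\ell_1}^{2d}$ and $\sigma',\tau'\in R_{\ell_2}^{2d}$, the
target of the $i$th map is $R_{j+\ell_i}^{2d}$, and all spaces are
complexified. Put
\[
 r_i=|\Res(p,q_i,\psi_-)|,\qquad \Theta_i=|\Delta_i|/r_i^{\,d}.
\]
The set where $r_1r_2\ne0$ is dense in $\mathcal Z$, as one sees by rotating
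$\psi$ in $SO(\beta)$.

Let $v,\varrho,\theta,U$ refer to the pair $(p,q_1)$. Reduce the first map modulo
$q_1$, evaluate on $Z_1$, and use \eqref{eq:theta} and \eqref{eq:poisson}. The
result is
\begin{equation}\label{eq:Theta}
 \Theta_1=C\,(v\varrho^{-j-\ell_1})^{-2d}\varrho^{-dj}\,|\theta(\psi|_{Z_1})| .
\end{equation}
The corresponding formula holds for $\Theta_2$ after the substitution
$y_2\mapsto-y_2$. In particular, both functions extend to positive continuous
functions on $\mathcal Z$.

\begin{lemma}\label{lem:exchange}
On $\mathcal Z$ we have $\Theta_1=\Theta_2$.
\end{lemma}

\begin{proof}
Assume that $r_1r_2\ne0$, and this time reduce modulo $\psi_-$. Up to sign,
$\Delta_1$ and $\Delta_2$ become the determinants of
\[
 (\sigma,\sigma')\mapsto\Gamma\sigma+q_1\sigma',\qquad
 (\sigma,\sigma')\mapsto\Gamma'\sigma'+q_2\sigma ,
\]
with values in $(R/\psi_-)^{2d}$. In $R/\psi_-$ we have
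$\Gamma'\Gamma=y^2=q_1q_2$. Therefore
\[
 q_1(\Gamma'\sigma'+q_2\sigma)=\Gamma'(\Gamma\sigma+q_1\sigma'),\qquad
 \det\Gamma'=(-q_1q_2)^d .
\]
Identify the graded pieces involved by powers of a linear form that has no zero
on $\{p=\psi_-=0\}$. The blocks of $\Gamma'$ then commute. By
\eqref{eq:cayley}, multiplication by $\Gamma'$ has determinant of modulus
$(r_1r_2)^d$. Taking determinants in the first identity gives
$r_1^{2d}|\Delta_2|=(r_1r_2)^d|\Delta_1|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gamma}]
Let $N\ge2$ and consider on $\mathcal Z$ the measure
\[
 \mathsf m=\Theta_1^{-1/2}\,\delta(\psi^2-q_1q_2)\,dq_1\,dq_2\,d\psi .
\]
Integration over $q_2$ leaves the delta function of $(R/q_1)_{2j}$, which is
$v\varrho^{-2j}\delta_V$. By Lemma~\ref{lem:generic}, \eqref{eq:Theta} and
$k=2+d/2$,
\[
 \mathsf m=C\,v^{d+1}\varrho^{-d\ell_1-kj}\,U(\psi|_{Z_1})\,d\psi\,dq_1 .
\]

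Let $f=f_2$ define $m_2$ distinct vertical lines. We integrate along the cosets
$\psi+fR_{\ell_1}^\beta$. By \eqref{eq:scale}, \eqref{eq:poisson} and
Proposition~\ref{prop:constant}, for almost every $\psi$,
\[
 \int U(\psi+f\chi)\,d\chi=\prod_{z\in Z_1}|f(z)|^{-k}\cdot I(\psi/f)
 =\varrho^{km_2}\,|\Res(p,q_1,f)|^{-k}\,\Phi .
\]
Here $|\Res(p,q_1,f)|=\prod_{P\in D_f}|q_1(P)|$, since $p$ is monic. The total
power of $\varrho$ is now $-\ell_1(d+k)$, as in \eqref{eq:G}.

Next, $(R/f)_j=\bigoplus_{i<N}x^i(\R[s,t]/f)_{j-i}$. Every summand has dimension
$m_2$, because $j-i\ge m_2-1$. Evaluation $(R/f)_j\to\R^{D_f}$ is therefore an
isomorphism. Its Jacobian is a constant times one Vandermonde determinant for
each line, that is, $C\prod_P|\partial_xp(P)|^{1/2}$. So the image of
$\mathsf m$ in the variables $q_1$ and $\psi(P)\in\R^\beta$ is
\[
 C\,G(p,q_1)\,dq_1\prod_{P\in D_f}\bigl(q_1(P)\,\partial_xp(P)\bigr)^{-k}\,d\psi(P).
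\]
The coordinate of $w^f(q_2)$ at $P$ is $\psi(P)^2/(q_1(P)\,\partial_xp(P))$.
Polar coordinates in $\R^\beta=\R^{2k}$ give
\begin{equation}\label{eq:half}
 \bigl(q_1,w^{f_2}(q_2)\bigr)_*\mathsf m
 =C\,G(p,q_1)\,dq_1\otimes\gamma^{\otimes m_2N}.
\end{equation}

By Lemma~\ref{lem:exchange} and the substitution $y_2\mapsto-y_2$, formula
\eqref{eq:half} also holds with the indices interchanged. Take $m_2=1$ and
$f_2=t$, and let $h\ge0$ be measurable. Integrating
$h(w^{f_1}(q_1))\,e^{-q_2(1,0,0)}$ against $\mathsf m$ in both ways, we obtain
\[
 \int h\bigl(w^{f_1}(q_1)\bigr)G(p,q_1)\,dq_1
 =C\,F_N(p)\int h\,d\gamma^{\otimes m_1N}.
\]
For $m_1=1$, the choice $h(w)=e^{-\sum w_P}$ shows that we may take $C=1$.

Finally let $N=1$ and $q=q_0s^2+q_1st+q_2t^2$, with real coefficients $q_i$.
Then $\ell=0$ and $Z=\{z,\bar z\}$, and $\Phi$ is a constant. We have
$\varrho=q_2$, and evaluation on $(R/q)_1$ has Jacobian
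$|\operatorname{Im}t(z)|$. Hence $v=\frac12(4q_0q_2-q_1^2)^{1/2}$ and
\begin{equation}\label{eq:base}
 G(p,q)=C\,(4q_0q_2-q_1^2)^{k-3/2}.
\end{equation}
Integration over $q_1$ gives $C(q_0q_2)^{k-1}$, as required.
\end{proof}

\subsection{Finite mass}

The next argument integrates over two interlacing forms in both orders. It
follows the pattern of Anderson's evaluation of the Selberg integral \cite{An}.

\begin{proposition}\label{prop:mass}
For $\alpha>0$,
\[
 M_N(\alpha):=\int_{\cH_N}F_N(p)\,e^{-\alpha(|a(p)|^2+|b(p)|^2)}\,dp
 =C\,\alpha^{-N-kN(N-1)} .
\]
In particular, $F_N$ is finite almost everywhere, and the image of $F_N\,dp$
under $(a,b)$ is tempered.
\end{proposition}

\begin{proof}
The case $N=1$ is a Gaussian integral. Let $N\ge2$. Apply
Proposition~\ref{prop:gamma} with $m=1$ to the set $1\le q(1,0,0)\le2$, and use
the homogeneity of $G$. This gives $F_N(p)=C\int G(p,q)\,dq$, where $q$ now runs
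over the positive forms of degree $N-1$ that are monic in $x$.

For fixed monic $q$, division in $x$ gives a volume-preserving change of
variables
\[
 p=(x-h)q-r,\qquad h\in\R[s,t]_1,\quad r\in(\cP/q)_N .
\]
The condition that $p\in\cH_N$ and $q$ is positive for $p$ expresses strict
interlacing on every vertical line. So does the condition that
$q\in\cH_{N-1}$ and $r$ is positive for $q$. The pair $(q,r)$ has $m=2$, and
$G(p,q)=G(q,r)$ almost everywhere.

On the line $(s,t)=(1,0)$ we have $p/q=x-h(1,0)-\sum_iw_i/(x-a_i(q))$, where
the $w_i$ are the residues of $r/q$. Comparing coefficients gives
\[
 |a(p)|^2=|a(q)|^2+h(1,0)^2+2\sum_iw_i ,
\]
and similarly for $b$. Integrate over $h$, and then over $r$ by
Proposition~\ref{prop:gamma} with $f=st$. The result is
$M_N(\alpha)=C\alpha^{-1-2k(N-1)}M_{N-1}(\alpha)$.
\end{proof}

\section{The product formula}\label{sec:product}

We write $J=J_k$. We use the bound
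$|J(a,\lambda)|\le\max_ge^{\langle ga,\operatorname{Re}\lambda\rangle}$
\cite{R99}. We also use the inversion formula for the Dunkl transform and the
fact that it is an automorphism of the Schwartz space \cite{dJ}.

\subsection{Rank-one perturbations}

Let $w_1,\dots,w_N$ be independent with law $e^{-w}\gamma(dw)$. For $u\in\R$ and
a symmetric function $\phi$, put $\cR_u\phi(a)=\E\,\phi(a')$. Here $a'$ lists the
zeros of
\[
 \Bigl(1-u\sum_i\frac{w_i}{x-a_i}\Bigr)\prod_i(x-a_i),
\]
which are the eigenvalues of $\operatorname{diag}(a)+u(\sqrt{w_iw_j})_{i,j}$. The
following known identity holds for all $k>0$. We include its derivation from
results of Okounkov and Olshanski.

\begin{lemma}\label{lem:rankone}
For $u\in\R$ and $\lambda\in\R^N$,
\[
 \cR_uJ(\cdot,i\lambda)=\prod_{j=1}^N(1-iu\lambda_j)^{-k}\,J(\cdot,i\lambda).
\]
\end{lemma}

\begin{proof}
Let $P_\mu$ be the monic Jack polynomial with parameter $1/k$, where $\mu$ has at
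most $N$ parts. For $A\in(0,\infty)^N$, let $A'$ list the zeros of the numerator
of $w_0/x+\sum w_i/(x-A_i)$ over the denominator $x\prod(x-A_i)$. Here $w_0$ is
a further independent gamma variable. If it has shape $k$, then $A'$ has the
Dixon--Anderson law \cite{An}, and the integral formula of
\cite[Section~6]{OO} reads
\[
 \E P_\mu(A')=\Pi(\mu)P_\mu(A),\qquad
 \Pi(\mu)=\frac{P_\mu(1^N)}{P_\mu(1^{N+1})}
 =\prod_{i=1}^N\frac{(k(N-i+1))_{\mu_i}}{(k(N-i+2))_{\mu_i}} .
\]
Apply it to $\mu+(r^N)$ and use
$\prod A_i'=w_0(w_0+\dots+w_N)^{-1}\prod A_i$. It follows that, when $w_0$ has
shape $k+r$, the eigenvalue is $\Pi(\mu+(r^N))/\Pi((r^N))$.

Take $A_i=1+a_i/r$ and $\mu_i=\lfloor r\lambda_i\rfloor$ with
$\lambda_1\ge\dots\ge\lambda_N>0$, and let $r\to\infty$. The eigenvalue tends to
$\prod(1+\lambda_i)^{-k}$. Since $w_0/r\to1$, the vector $r(A'-1)$ tends in law
to $a'$ with $u=-1$. By \cite[Section~4]{OO}, $P_\mu(1+a/r)/P_\mu(1^N)$ tends to
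$J(a,\lambda)$ locally uniformly in $a$. Finally,
$0\le P_\mu(A')/P_\mu(1^N)\le(\max A_i)^{|\mu|}$, which stays bounded. Hence
\[
 \cR_{-1}J(\cdot,\lambda)=\prod_i(1+\lambda_i)^{-k}J(\cdot,\lambda).
\]
By the bound on $J$, both sides are holomorphic for
$\operatorname{Re}\lambda_i>-1$. The case of general $u$ follows from
$J(ua,\lambda)=J(a,u\lambda)$.
\end{proof}

\subsection{Identification of the measure}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:curves}]
The case $N=1$ is immediate, so let $N\ge2$. Consider the measure
$G(p,q)e^{-q(1,0,0)}\,dp\,dq$ on pairs with $p\in\cH_N$ and $q\in\cP_{N-1}$
positive. Its $p$-marginal is $F_N\,dp$. By Propositions~\ref{prop:gamma}
and~\ref{prop:mass}, given $p$, the residues of $q/p$ on any one vertical line
are independent with law $e^{-w}\gamma(dw)$.

The map $(p,q)\mapsto(p-usq,q)$ preserves strict interlacing, Lebesgue measure
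and $G$. It fixes $b(p)$ and perturbs $a(p)$ and $c(p)$ as in the definition of
$\cR_u$. Apply this change of variables to the integral of
$\phi(a(p-usq))\,g(b(p))\,h(c(p))$. We obtain
\begin{equation}\label{eq:ward}
 \int\cR_u\phi(a)\,g(b)\,h(c)\,F_N\,dp
 =\int\phi(a)\,g(b)\,\cR_{-u}h(c)\,F_N\,dp
\end{equation}
for symmetric functions with $\phi$ Schwartz, $g\in C_c$ and $h$ bounded.

Fix $g$ and $\lambda\in\R^N$. For symmetric $\varphi\in C_c^\infty(\R^N)$ put
\[
 \phi(a)=\int\varphi(\xi)J(a,-i\xi)\,\omega_k(\xi)\,d\xi,\qquad
 \Lambda(\varphi)=\int\phi(a)\,g(b)\,J(c,i\lambda)\,F_N\,dp .
\]
By Proposition~\ref{prop:mass}, $\Lambda$ is a symmetric distribution. Put
$Q_u(\xi)=\prod_j(1+iu\xi_j)^{-k}$. Then \eqref{eq:ward} and
Lemma~\ref{lem:rankone} give $\Lambda(Q_u\varphi)=Q_u(\lambda)\Lambda(\varphi)$.

The Taylor coefficients of $Q_u$ at $u=0$ generate the symmetric polynomials. So
$Q\Lambda=Q(\lambda)\Lambda$ for every symmetric polynomial $Q$. Thus $\Lambda$ is
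supported on the orbit of $\lambda$, and $\Lambda(Q)=Q(\lambda)\Lambda(1)$. Since
polynomials are dense in $C^\infty$, it is a multiple of evaluation at
$\lambda$. By Dunkl inversion and density, there is a number $K_\lambda(g)$ with
\begin{equation}\label{eq:eigen}
 \int\phi(a)\,g(b)\,J(c,i\lambda)\,F_N\,dp
 =K_\lambda(g)\int\phi(a)J(a,i\lambda)\,\omega_k(a)\,da
\end{equation}
for all symmetric Schwartz functions $\phi$. The map $(p,q)\mapsto(p-utq,q)$
gives the same statement with $a$ and $b$ interchanged.

For $\lambda=0$, the two statements show that the image of $F_N\,dp$ under
$(a,b)$ is $C\omega_k(a)\omega_k(b)\,da\,db$. Let $\nu_{a,b}$ be the conditional
law of $c$. It is a probability measure. For general $\lambda$, the two
statements show that
\[
 \frac{1}{J(a,i\lambda)J(b,i\lambda)}\int J(c,i\lambda)\,d\nu_{a,b}(c)
\]
is almost everywhere independent of $a$ and of $b$. The sum of the squared zeros
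of $p(\cdot,s,t)$ is a nonnegative quadratic form in $(s,t)$, so
$|c|\le|a|+|b|$. Letting $a,b\to0$ shows that the constant is $1$.

Use this for a countable dense set of $\lambda$ and continue analytically. We
obtain \eqref{eq:product} for almost every $(a,b)$ and all $\lambda\in\C^N$. The
bound on $|c|$ allows us to take weak limits, which gives a probability measure
satisfying \eqref{eq:product} for every $(a,b)$. It is unique by Dunkl
inversion.

The closure of $\cH_N$ consists of all monic forms with only real zeros on every
vertical line \cite{Nu}. These are exactly the forms $\det(x-sA-tB)$ with $A,B$
real symmetric \cite{HV,LPR}. Hence the image of $\cH_N$ under $(a,b,c)$ is a
dense semialgebraic subset of the closed semialgebraic set
$\{(a,b,c):c\in\Horn(a,b)\}$. This gives the inclusion of the support, which
survives weak limits. It also shows that the two sets differ by a null set of
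the hyperplane $\sum c_i=\sum a_i+\sum b_i$.

Restriction of $p$ to the three lines is an affine map onto the triples of monic
polynomials that satisfy this trace condition. Since $\cH_N$ is open and
$F_N>0$, the image of $F_N\,dp$ has the same null sets as Lebesgue measure on
the image of $\cH_N$. Passing from coefficients to zeros preserves null sets.
Fubini's theorem now gives the last assertion of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:translation}]
By \eqref{eq:product}, $\tau_b$ multiplies the Dunkl transform of a symmetric
Schwartz function by $J(b,i\xi)$. So it is the average of the Dunkl translations
over the orbit of $b$. Taking $\xi=0$ shows that it preserves the measure
$\omega_k\,da$. Jensen's inequality gives $|\tau_bf|^r\le\tau_b|f|^r$, and we
integrate. The case $r=\infty$ holds because $\nu_{a,b}$ has mass one.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

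\subsection{Conics}

For $N=2$, write $p=(x-h_0)^2-H$, where $h_0$ is a linear form and $H$ a positive
definite quadratic form in $(s,t)$. For $q=x-h_0-h$, the remainder in the proof
of Proposition~\ref{prop:mass} is $r=H-h^2$. By \eqref{eq:base},
\[
 F_2(p)=C\int_{H-h^2>0}\det(H-h^2)^{k-3/2}\,dh=C\,(\det H)^{k-1}.
\]
This is the density of the Gram matrix of two Lebesgue distributed vectors in
$\R^{\beta+1}$. So for $N=2$, Theorem~\ref{thm:curves} reduces to the addition of
two vectors, and \eqref{eq:product} to Gegenbauer's product formula.

\subsection{The four values}\label{sec:four}

For any integer $\beta$, Clifford modules supply matrices with
$\Gamma'\Gamma=y^2$, which is the relation behind Lemma~\ref{lem:exchange}. The
restriction on $\beta$ comes from Lemma~\ref{lem:harmonic}. It needs the quartic
identity \eqref{eq:fierz} for matrices of size exactly $2(\beta-4)$, and the
normed division algebras provide it.

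The resulting multiplicities are $k=1+h^\vee/6$, where $h^\vee=9,12,18,30$ is the
dual Coxeter number of $F_4,E_6,E_7,E_8$. The weight \eqref{eq:U} was suggested
by the free field realizations of affine vertex algebras at level $-k$ in
\cite{BMR,ELS} and by the collapsing levels of \cite{AKMPP}. No result from
these papers is used in the proofs.

\end{document}
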